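# Lagrangian rational homology spheres in $\mathbb{CP}^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Lagrangian rational homology sphere in $\mathbb{CP}^3$ is diffeomorphic to $\mathbb{RP}^3$ or to the Chiang Lagrangian. This answers a question of Mikhalkin. The proof attaches a number to each irreducible local system on the Lagrangian and shows that it is a CM point of the modular curve mirror to $\mathbb{CP}^3$.

## 1. Introduction

Two Lagrangian rational homology spheres in $\mathbb{CP}^3$ are well known: $\mathbb{RP}^3$ and the Chiang Lagrangian $L_\Delta=S^3/\Gamma_\Delta$, where $\Gamma_\Delta$ is binary dihedral of order 12 [Ch]. The Floer theory of $L_\Delta$ was computed by Evans and Lekili [EL], and with local systems of higher rank by Konstantinov [K1]. Mikhalkin asked whether any other rational homology sphere has a Lagrangian embedding in $\mathbb{CP}^3$ [Mi, Question 6.22]. This is also Problem J.5 of [Ev].

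The best previous results are the following.

- Seidel proved that $H^1(L;\mathbb Z/8)\ne0$, which excludes $S^3$ [Se].
- Konstantinov and Smith proved that minimal Maslov number 4 forces $L\cong\mathbb{RP}^3$ [KS].
- Using higher rank local systems, Konstantinov proved that every Lagrangian rational homology sphere in $\mathbb{CP}^3$ is a spherical space form, and restricted its fundamental group [K2]; see [Ev, J.5]. Infinitely many lens spaces and prism manifolds remained possible.

We settle the remaining cases.

**Theorem A.** *Let a finite group $G\subset SO(4)$ act freely on $S^3$. If $L=S^3/G$ has a Lagrangian embedding in $\mathbb{CP}^3$, then $G\cong\mathbb Z/2$ or $G\cong\Gamma_\Delta$.*

Each of these groups determines the space form, and a closed 3-manifold with $b_1=0$ is a rational homology sphere. With [K2] we therefore obtain the classification.

**Theorem B.** *A closed connected 3-manifold with $b_1=0$ has a Lagrangian embedding in $\mathbb{CP}^3$ if and only if it is diffeomorphic to $\mathbb{RP}^3$ or $L_\Delta$.*

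We do not address uniqueness up to Hamiltonian isotopy.

**Outline.** Cutting out $L$ gives a symplectic orbifold (§2). A limit of its quantum cohomology is a family of Frobenius algebras with a parameter $\varepsilon$ (§§3–4). At $\varepsilon=0$ we see the quantum cohomology of $\mathbb{CP}^3$, together with one number $\lambda_i$ for each irreducible representation of $G$ (§5). The family gives an orthogonal local system of rank at most four on an algebraic surface (§6). The Corlette–Simpson theorem then forces $\lambda_i^4\in\{0,81\}$ (§7). This leaves one unwanted group, $\mathbb Z/4$, which is excluded in §8.

The degeneration at $\varepsilon=0$ is modelled on conifold transitions [STY, LLW], and the relations of §5 on the open WDVV equations [ST]. For $L_\Delta$, the values $81$ and $0$ match the disc counts in [EL] and [K1]. We do not use this match.

**Results used.**

**(GW)** We use genus zero Gromov–Witten theory of symplectic orbifolds, with its usual axioms [CR], and the degeneration formula [CLSZ] (summarised in [HH]). For a global quotient we use the $G$-graded refinement that records the monodromy of the covers [JKK, Pe]. It is recalled in §3.

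**(CS)** Let $\Sigma$ be smooth and quasi-projective. A representation $\pi_1(\Sigma)\to SL_2(\mathbb C)$ that is not virtually abelian factors projectively through a morphism to an orbicurve, or through a tautological representation of a polydisk Shimura orbifold [CS; LPT, Corollary B]. In the second case its adjoint traces are integers of a totally real number field.

**(Sch)** If $\tau$ in the upper half-plane $\mathbb H$ and $j(\tau)$ are both algebraic, then $\tau$ is quadratic [Sc].

**(Mod)** Put $f=(\eta(\tau)/\eta(2\tau))^{24}$, $\lambda^4=(f+64)^2/f$ and $\varpi=\eta(\tau)^2\eta(2\tau)^2$. Then
$$\varpi=\sum_{d\ge0}\frac{(4d)!}{d!^4}\lambda^{-4d-1},$$
and the solutions of its third order hypergeometric equation are $\varpi\cdot(a\tau^2+b\tau+c)$. The function $\lambda^4$ is a Hauptmodul for $\Gamma_0(2)^+$. The map $\lambda:\mathbb H\to\mathbb C$ is onto and is ramified, with index two, exactly over $\lambda^4=256$. Its deck group has index four in $\Gamma_0(2)^+$ and is generated by the involutions
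$$\gamma_k=\frac1{\sqrt2}\begin{pmatrix}2k&-2k^2-1\\2&-2k\end{pmatrix},\qquad k\in\mathbb Z.$$
See [LY, Go]. From $j(\tau)=(f+256)^3/f^2$ and $j(2\tau)=(f+16)^3/f$ we get
$$j(\tau)j(2\tau)=(\lambda^4+144)^3,\qquad (j(\tau)-j(2\tau))^2=\lambda^4(\lambda^4-256)(\lambda^4-81)^2. \tag{1}$$

Throughout, $d_1=1,d_2,\dots,d_r$ are the dimensions of the irreducible complex representations of $G$, and $n_i=|G|/d_i$. Degrees are complex degrees, and $\deg$ also denotes the grading operator.

## 2. The orbifold

Perform the symplectic cut of $\mathbb{CP}^3$ along a small cosphere bundle of $L$, using the round geodesic flow. The inner piece is the quotient of the quadric threefold by $G$. Call the outer piece $Y$. It contains the divisor $Z=[\tilde Z/G]$, where $\tilde Z=\mathbb P^1\times\mathbb P^1$. Near $Z$ it is modelled on $[N/G]$, where $N=\mathcal O(-1,-1)$. We use almost complex structures that are standard there.

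Let $x_1,x_2$ be the standard generators of $H^2(\tilde Z)$. Restriction $H^*(Y;\mathbb Q)\to H^*(\tilde Z;\mathbb Q)$ is onto, with kernel
$$K=H^*(\mathbb{CP}^3,L)=\operatorname{span}(H,H^2,C,\mathrm{pt}).$$
Here $H$ is the hyperplane class and $C$ is dual to a normal 2-sphere of $L$. We have $c_1(Y)=4H-Z$. Define $D\in H^2(Y;\mathbb Q)$ and $\kappa\in\mathbb Q$ by
$$D|_{\tilde Z}=\tfrac12(x_1-x_2),\qquad \int DH^2=0,\qquad \kappa=-4\int HD^2 .$$
Orient $C$ so that $\int CD=1$. Then $4H\cup D=-\kappa C$.

**Lemma 1.** *The number $4\kappa$ is an integer congruent to $0$ or $1$ modulo $4$. In the second case $H_1(L)$ has an element of order four.*

*Proof.* Since $T\mathbb{CP}^3|_L$ is trivial, $4H$ lifts to $H^2(\mathbb{CP}^3,L;\mathbb Z)$. Since $H^3(\mathbb{CP}^3)=0$, some integral class $D_0$ on $\mathbb{CP}^3\setminus L$ has degree one on the normal sphere. Put $q=\int 4H\cdot H\cdot D_0\in\mathbb Z$. Then $D=D_0-qH/4$ away from $Z$, so $\kappa\equiv q^2/4 \pmod{\mathbb Z}$. If $2H|_L=0$, then $2H$ also lifts, and $q$ is even. ∎

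Define the *energy* of a curve class $\beta$ to be $k(\beta)=4H\cdot\beta\in\mathbb Z$. The symplectic class is a positive multiple of $H$ minus a positive multiple of $Z$. So curves in $Z$ have energy zero, and all other curves have positive energy. For given energy and insertions, the dimension formula fixes $Z\cdot\beta$, and only finitely many classes contribute.

Near $L$, the bundle $\mathcal O(1)$ comes from a character of $G$. Hence $H$ is the Chern class of an orbifold line bundle on $Y$. In particular, **an invariant with only untwisted insertions vanishes unless $4\mid k(\beta)$.**

**Lemma 2.**

(a) *A primary invariant with $\beta\neq0$, whose insertions include homogeneous classes $a_1,\dots,a_m\in K$, vanishes unless $k(\beta)\ge\sum(\deg a_i-1)$.*

(b) *The sum of $\langle\psi^{4d-2}\mathrm{pt}\rangle_\beta$ over classes with $k(\beta)=4d>0$ and $Z\cdot\beta=0$ is $1/d!^4$.*

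*Proof.* Consider connected genus zero relative maps to $(Y,Z)$ of energy $k$, with no interior markings. Let $\ell_j>0$ be the contact orders, and let $\iota_j$ be the ages on $T\tilde Z$ of the monodromies at the contact points. The virtual dimension is
$$k-\sum_j(2\ell_j+\iota_j-1).$$
The canonical bundle of $\tilde Z$ is equivariantly $N^{\otimes2}$. So each bracket is an integer, and hence is nonnegative.

For (a), degenerate $Y$ to the normal cone of $Z$. Keep the $a_i$ on $Y$ and put the twisted insertions on the other piece. Unit insertions give zero. Every insertion $a$ on the $Y$ side uses up $\deg a-1\ge0$ dimensions. Summing over the components on that side gives the bound.

For (b), apply the degeneration formula both to this degeneration and to the cut of $\mathbb{CP}^3$, with the point on $Y$. The insertion uses up $4d$ dimensions. So there is exactly one component on the $Y$ side, and all its brackets vanish.

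A component on the other side would then have exactly one marking. That side is a global quotient by $G$, so the monodromy at this marking would be trivial. Then $\ell_j\ge1$ and the bracket is positive, a contradiction. Thus both absolute counts equal the relative count with no contact points. For $\mathbb{CP}^3$ the count is $1/d!^4$. ∎

On $\mathcal H=H^*_{CR}(Y;\mathbb C)$ define the quantum product by
$$\langle a*b,c\rangle=\sum_\beta\langle a,b,c\rangle_\beta\;t^{k(\beta)}e^{\varepsilon D\cdot\beta}.$$
This is a formal series in $t$ with coefficients in $\mathbb Q[e^{\pm\varepsilon/m}]$, for some $m$ divisible by 4. If $G$ is a 2-group, then $D$ is defined over $\mathbb Z[1/2]$, and we take $m$ to be a power of 2. "Algebraic" will refer to the coordinate $e^{\varepsilon/m}$. The dimension and divisor axioms give
$$\partial_\varepsilon(c_1*)=(D*)+[D*,\deg]. \tag{2}$$

## 3. The algebra at $t=0$

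At $t=0$ only curves in $Z$ contribute, and multiplication by classes in $K$ is classical. The quotient $\mathcal H/K$ is the quantum cohomology of $[N/G]$. It is the invariant part of an associative $G$-graded algebra
$$A=\bigoplus_{g\in G}A_g,\qquad A_g=H^*(N^g).$$
This algebra has the following properties.

- If $a\in A_g$, then $ab=g(b)a$.
- For $g\ne1$, the Poincaré pairing of $A_g$ with $A_{g^{-1}}$ is perfect and invariant under multiplication.
- The product $A_g\otimes A_h\to A_{gh}$ depends only on $g,h\in SO(4)$, and is invariant under simultaneous conjugation in $SO(4)$.

Each $A_g$ has rank four. An element $g\neq1$ has no eigenvalue $1$, so its centraliser in $SO(4)$ is connected. Hence the sector of $\mathcal H$ belonging to the class of $g$ is $A_g$, and $\dim\mathcal H=4r+4$. Since $g$ is conjugate to $g^{-1}$ in $SO(4)$, there is also an $A_1$-linear isomorphism $\iota:A_g\to A_{g^{-1}}$, independent of $\varepsilon$.

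For degree reasons, only ruling lines correct the products $x_j*x_l$. Thus
$$A_1=\mathbb C[x_1,x_2]/(x_1^2-e^{\varepsilon/2}Z,\;x_2^2-e^{-\varepsilon/2}Z),\qquad Z=-x_1-x_2 .$$
The functional $\int_{\tilde Z}$ is the residue form of this presentation. Put $\sigma=\sinh(\varepsilon/2)$. For small $\varepsilon\ne0$, the algebra $A_1$ has three factors. One is $\mathbb C[D]/D^2$, on which $Z=0$. The other two are reduced points with $D=-\sigma$ and
$$Z=Z_-=4\sinh^2(\varepsilon/4)\qquad\text{or}\qquad Z=Z_+=4\cosh^2(\varepsilon/4).$$
The Jacobian of the two relations at the minus point is $-2Z_-$. Over $\mathcal O=\mathbb C\{\varepsilon\}$, the plus point splits off, and the remaining factor is $\mathcal O[D]/D^2(D+\sigma)$.

**Lemma 3.** *For $g\neq1$, the $A_1$-module $A_g$ is free on one generator $\phi_g$, and $\phi_g\phi_{g^{-1}}\in Z\cdot A_1^\times$.*

*Proof.* Let $g$ have eigenvalues $e^{\pm2\pi\sqrt{-1}\theta_j}$, with $0<\theta_1\le\theta_2\le\frac12$. Its fixed locus consists of its isotropic eigenlines. At an eigenline of weight $\theta_1$, the weights along the two rulings are $a_1=\theta_2-\theta_1$ and $a_2=1-\theta_1-\theta_2$, in a suitable order. Computing ages gives a basis $b_0,b_1,b_2,b_3$ of $A_g$ with degrees
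$$1-\theta_1,\quad 2-\theta_2,\quad 1+\theta_2,\quad 2+\theta_1 .$$

For $l=1,2,3$, the coefficient of $b_l$ in $x_j*b_0$ counts curves of total degree $a_1,a_2,-2\theta_1$ respectively. The last coefficient therefore vanishes. If $a_l=0$, the coefficient is a cup product. If $a_l>0$, the bidegree is determined modulo $\mathbb Z^2$ by the endpoints. The only curves are then the maps $z\mapsto z^{a_l}$ onto the rulings joining the two fixed components. Their infinitesimal deformations have the expected dimension, so they are unobstructed. Hence
$$x_j*b_0\in\mathbb C^\times b_j+\mathbb Cb_0\qquad(j=1,2).$$

The span of $b_0,b_1,b_2$ is the annihilator of $\iota b_0$. It is not a submodule, because $\iota b_0$ is not an eigenvector of $x_1$. So $b_0$ generates $A_g$ for every $\varepsilon$, and $A_g$ is free.

The functional $a\mapsto\langle a\phi_g,\phi_{g^{-1}}\rangle$ is now a Frobenius form on $A_1$. It therefore equals $\int_{\tilde Z}u*a$ for a unit $u$. So $\phi_g\phi_{g^{-1}}$ is $u$ times the Thom class $Z$. ∎

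For small $\varepsilon\ne0$, split $\mathcal H|_{t=0}$ into a *small* factor $\mathcal S_0$, on which $Z$ is nilpotent, and a *large* factor, on which $Z$ is invertible. Their dimensions are $2r+4$ and $2r$. Write $a^s$ for the small component of $a$. Put
$$F=\operatorname{span}(H^2,C,\mathrm{pt})\oplus\bigoplus_{(g)\ne1}D(D+\sigma)A_g .$$
This is an isotropic subbundle of rank $r+2$, also at $\varepsilon=0$. For $\varepsilon\ne0$, its orthogonal $F^\perp$ is the sum of $F$ and the large factor.

**Lemma 4.**

(a) *The large factor is semisimple, with idempotents $\mathsf e_i^\pm$ for $1\le i\le r$. The $\mathsf e^+_i$ are holomorphic at $\varepsilon=0$, and $\langle\mathsf e_i^-,\mathsf e_i^-\rangle=-1/(2n_i^2Z_-^2)$.*

(b) *Write the eigenvalue of $a\in\mathrm{pt}^\perp$ on $\mathsf e_i^-$ as $-n_i\sigma\,\alpha_i(a)$. The functionals $\alpha_i$ are holomorphic and linearly independent at $\varepsilon=0$. There they satisfy*
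$$\alpha_i(H)=0,\qquad\alpha_i(D)=1/n_i,\qquad \sum d_i\alpha_i=\langle C,\cdot\rangle .$$

(c) *The algebra $\mathcal S_0$ is local. Its maximal ideal satisfies $\mathfrak m_0^2=F$, $\mathfrak m_0^3=\mathbb C\,\mathrm{pt}$ and $\mathfrak m_0^4=0$. The cubic form on $\mathfrak m_0/\mathfrak m_0^2$ defines a smooth hypersurface.*

*Proof.* Put $\phi_1=1$ and write $\phi_g\phi_h=c(g,h)\phi_{gh}$. At the minus point, the vanishing orders of $c(g,h)$ in $\varepsilon$ form a cocycle. They equal $o_g+o_h-o_{gh}$ for a unique function $o:G\to\mathbb Q$, which can be computed on cyclic subgroups. Conjugation gives $o_g=o_{g^{-1}}$, and Lemma 3 gives $o_g+o_{g^{-1}}=2$ for $g\ne1$.

So $1$ and the elements $\phi_g/\sigma$ span a twisted group algebra over $\mathcal O$. The twisting is trivial, since $H_2(G)$ is a quotient of $H_2(S^3/G)=0$. The plus point gives $\mathcal O[G]$ without rescaling. In both cases $G$ acts by conjugation, so the invariant part is the centre of the group algebra.

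The $i$th central idempotent has coefficient $d_i^2/|G|$ at the identity. Combining this with $\int_YZ*a=|G|^{-1}\int_{\tilde Z}a$ and the Jacobian above gives (a).

At the minus point, $D$ maps to $-\sigma$, the classes $Z$ and $x_1x_2$ map to $O(\varepsilon^2)$, and $\phi_g$ maps to $\sigma g$ times a unit. This gives (b). The last formula there is obtained by taking the coefficient of the identity.

For (c), work in the small part of $A$. There $\phi_g\phi_{g^{-1}}=0$ for $g\ne1$. So $D$ and the twisted sectors span an ideal $\mathfrak n$. It is spanned by nilpotent elements, hence is nilpotent.

Let $ghk=1$ with $g,h,k\ne1$. We claim that $c(g,h)$ is not a unit in $\mathbb C[D]/D^2$. It is a unit exactly when $\langle D\phi_g\phi_h,\phi_k\rangle\ne0$, and this condition is cyclically symmetric. Let $|g|\geq1$ denote the $\mathfrak n$-adic order of $\phi_g$, which is a class function. If $c(g,h)$ were a unit, we would get
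$$|g^{-1}|+|h^{-1}|+|k^{-1}|\ge2(|g|+|h|+|k|).$$
Two unit quaternions can be simultaneously conjugated to their inverses, and so can $g,h\in SO(4)$. The same inequality would then hold with all three elements inverted. This is a contradiction, which proves the claim.

It follows that $\mathcal S_0$ is local and that $\mathfrak m_0^2\subset F+\mathbb CH$. Pairing with $H^2$ gives $\mathfrak m_0^2\subset F$. As $F$ is isotropic, $\mathfrak m_0^3\subset\mathbb C\,\mathrm{pt}$, and the cubic form descends to $\mathfrak m_0/F=\mathrm{pt}^\perp/F^\perp$. Subtracting the large factor from the full product gives
$$\langle a^s*b^s,c^s\rangle=-\frac1\varepsilon\sum_i n_i\,\alpha_i(a)\alpha_i(b)\alpha_i(c)+\text{holomorphic}. \tag{3}$$
Rescale the variables $\alpha_i$ by $\varepsilon^{1/3}$ and use $\int H^3=1$. The cubic then tends to a Fermat cubic in $r+1$ variables. It is therefore smooth for small $\varepsilon\ne0$, and the inclusions above are equalities. ∎

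## 4. The limit

Over a Zariski neighbourhood $U$ of $\varepsilon=0$ we have the self-dual flag
$$\mathcal H\supset\mathrm{pt}^\perp\supset F^\perp\supset F\supset\mathbb C\,\mathrm{pt}.$$
Give its successive quotients the weights $0,1,\frac32,2,3$. Choose an adapted frame over $\mathbb Q$, sector by sector, which is constant in the untwisted sector. Give $t$ weight one. Let $\mathrm{Fil}^k\subset\mathcal H[[t]]$ be the span of the terms of weight at least $k$.

Fix a small $\varepsilon\ne0$. Lift the splitting to $\mathcal H[[t]]=\mathcal S\times\Lambda$, and let $\mathfrak m$ be the maximal ideal of the small factor $\mathcal S$.

**Lemma 5.** *We have $\mathrm{Fil}^k=\mathfrak m^{\lceil k\rceil}\oplus t^{\lceil k-3/2\rceil}\Lambda$, where negative exponents are read as zero.*

*Proof. Step 1: the $\mathfrak m$-adic associated graded of $\mathcal S$ is free over $\mathbb C[t]$.*

Use the big quantum product $\circ$. The direction $4H$ is $t\partial_t$, and the product does not depend on the coordinate along $1$. Write the remaining coordinates as $(\tau',\tau'')$, with $\tau''\in K'=\operatorname{span}(H^2,C,\mathrm{pt})$. By Lemma 2(a), the product is defined over $\mathbb C[\tau''][[t,\tau']]$ and is independent of $\tau''$ at $t=0$. The unit of $\mathcal S_0$ lifts to an idempotent $P$ over this ring.

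Take constant vectors representing a basis of $\mathfrak m_0/\mathfrak m_0^2$ and multiply them by $P$. Suitable monomials in them, of degrees $0$ to $3$, form a basis of the small factor adapted to the powers of $\mathfrak m_0$. We must show that a structure constant with input degrees $i,j$ and output degree $l<i+j$ is divisible by $t^{i+j-l}$. This can be checked after completing at any one value of $\tau''$.

Let $\mathcal E=c_1+(1-\deg)\tau$ be the Euler field, and put $\xi=P\circ\mathcal E$. At the origin, $Z^s$ lies in $K$ and is orthogonal to $H^2$, so it lies in $K'$. We can therefore choose $\tau''$ so that $\xi=4H$ at $t=\tau'=0$. Complete at this point.

The identity $\mathrm{Lie}_{a\circ b}(\circ)=a\circ\mathrm{Lie}_b(\circ)+b\circ\mathrm{Lie}_a(\circ)$ of [HM] gives $\mathrm{Lie}_P(\circ)=0$. Together with $\mathrm{Lie}_{\mathcal E}(\circ)=\circ$, it shows that
$$\partial a=[\xi,a]+P\circ a$$
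is a derivation of the algebra. It covers the derivation $\xi$ of the coefficient ring, where we drop the component of $\xi$ along $1$. The latter derivation preserves the maximal ideal.

On the closed fibre, $\partial=P-d\xi$. It vanishes on the large factor, which is reduced. On $\mathfrak m_0/\mathfrak m_0^2$ it preserves a smooth cubic up to scale. The partial derivatives of a smooth cubic have no linear syzygy, so $\partial$ acts there as a scalar. The scalar is $1$, because $\partial H=H$. Hence $\partial$ acts on $\mathfrak m_0^j/\mathfrak m_0^{j+1}$ by $j$, and $d\xi$ has eigenvalues in $\{0,-1,-2\}$ on $\mathrm{pt}^\perp$.

The semisimple part of $\partial$ is thus a grading. A unit multiple of $t$ has weight one, and the other coordinates can be chosen homogeneous of weight at most zero. The small factor has a homogeneous basis with weights $0,1,2,3$. A homogeneous function of weight $k>0$ is divisible by $t^k$. This proves the divisibility in the homogeneous basis. It follows in the monomial basis, which is adapted to the same filtration. Now set $\tau=0$.

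*Step 2: the position of the flag.*

By Lemma 2(a), $\mathrm{pt}*a\equiv\langle a,\mathrm{pt}\rangle\mathrm{pt}\pmod{t^2}$. So $\langle\cdot,\mathrm{pt}\rangle$ is a ring homomorphism to $\mathbb C[t]/t^2$. It kills $\Lambda$ and $\mathfrak m^2$. In particular, the large component of $\mathrm{pt}$ lies in $t^2\Lambda$.

For $a\in F^\perp$, Lemma 4 gives $a^s\equiv ctP\pmod{\mathfrak m^2}$ for some constant $c$. Applying the homomorphism gives $c=0$, so $a^s\in\mathfrak m^2$.

Consequently $\mathrm{pt}^s\equiv ty+c't^2P\pmod{\mathfrak m^3}$, where $y$ is a constant combination of the basis monomials of degree one. Multiplying by $\mathfrak m$ and reducing modulo $t^2$ gives $y\,\mathfrak m_0\subset\mathfrak m_0^3$. So $y=0$. Then $0=\langle\mathrm{pt},\mathrm{pt}\rangle=2c't^2+O(t^3)$, and hence $\mathrm{pt}^s\in\mathfrak m^3$.

Each frame vector therefore lies in the asserted step of the filtration. By Step 1, these vectors induce a $\mathbb C[t]$-basis of its associated graded. So the two filtrations agree. ∎

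For homogeneous $a\in K$, define
$$I_a(w,\varepsilon)=\langle a,1\rangle+\sum_{Z\cdot\beta=0,\ k(\beta)>0}\langle a\,\psi^{k(\beta)+1-\deg a}\rangle_\beta\;w^{k(\beta)}e^{\varepsilon D\cdot\beta}.$$
This is a series in $w^4$ with coefficients in $\mathbb Q[e^{\pm\varepsilon/m}]$.

Let $V=V^0\oplus\dots\oplus V^3$ have the graded basis
$$1;\qquad H,y_1,\dots,y_r;\qquad H^2,C_1,\dots,C_r;\qquad\mathrm{pt}.$$
Give it the symmetric pairing with $\langle1,\mathrm{pt}\rangle=\langle H,H^2\rangle=\langle y_i,C_i\rangle=1$ and all other pairings zero. Embed $K$ in $V$ by $C=\sum d_iC_i$.

**Proposition 6.** *For small $\varepsilon\ne0$, there is a commutative Frobenius algebra structure $*$ on $V$, with unit $1$, that has the following properties. Put $E=4H*$.*

(i) $a*b=-\varepsilon^{-1}\sum_in_i\langle a,C_i\rangle\langle b,C_i\rangle C_i+\text{holomorphic}$.

(ii) *There is a holomorphic $D(\varepsilon)\in V^1$ with $D(0)=\sum y_i/n_i$ and $\partial_\varepsilon E=(D*)+[D*,\deg]$. On $K$, the degree one part of $D*$ is the cup product with $D$.*

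(iii) *We have $E=\rho+E_1+\dots+E_4$, where $E_k$ has degree $1-k$. Here $\rho=4H\cup$ on $\mathbb C1\oplus K$, while $\rho C_i=0$ and $\rho y_i=-\kappa d_iC$.*

(iv) *Let $\Phi(w)w^\rho$, with $\Phi(0)=1$, be the fundamental solution of $w\partial_wS=(\rho+\sum w^kE_k)S$. Then $\langle\Phi(w)a,1\rangle=I_a$ for $a\in K$.*

(v) *The same functions $I_a$ arise as in (iv) from a matrix $E^{\rm alg}$ of the same graded shape. It is conjugate to $E$, and its entries are regular on $U$ and defined over $\mathbb Q$.*

*Proof. The product.* Take the associated graded of $\mathcal S$ at $t=1$. By Lemma 5 it has a basis consisting of the frame vectors of integral weight.

Let $a$ be such a vector, of weight $k\ge1$. Its eigenvalue on the lift of $\mathsf e_i^-$ is $-n_i\sigma\alpha_i(a)t^{k-1}+O(t^k)$. This extends the definition of $\alpha_i$, and we put $\alpha_i(1)=0$.

The number $\alpha_i(a)$ is holomorphic at $\varepsilon=0$. To see this, use Lemma 4 to choose a holomorphic $y\in\mathrm{pt}^\perp$ whose large component at $t=0$ is $\sigma\mathsf e_i^-$. The class of $y*a$ in $\mathrm{gr}^{k+1/2}$ is $-n_i\sigma^2\alpha_i(a)t^{k-1}\mathsf e_i^-$, and it is holomorphic. By Lemma 4(a), the square of its coefficient in $F^\perp/F$ is a unit times $\alpha_i(a)^2$.

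Subtracting the large factor, as before, now proves (3) for the whole limit product.

*The connection.* Adjoin a variable $z$ of weight one, and consider the commuting operators
$$\mathcal T=zt\partial_t-4H*,\qquad\mathcal N=z\partial_\varepsilon-D*.$$
By Lemma 5, $\mathcal T$ raises the filtration by one.

The derivative $\partial_\varepsilon$ lowers weights by at most $\frac12$. Indeed, the untwisted flag is constant. In a twisted sector, $F$ is an isotropic line for the constant form $\langle a,\iota b\rangle$, which is symmetric because $A_g$ is cyclic. So $\partial_\varepsilon F\subset F^\perp$.

Thus, for integral $k$, the operator $\mathcal N$ induces a map $B:\mathrm{gr}^k\to\mathrm{gr}^{k+1/2}$, and it acts on $\mathrm{gr}^{k+1/2}$ by $\sigma$. For $\varepsilon\ne0$, every class in $\mathrm{gr}^k$ therefore has a lift $v$ with $\mathcal Nv\in\mathrm{Fil}^{k+1}$. This lift is unique modulo $\mathrm{Fil}^{k+1}$, so the class of $\mathcal Nv$ in $\mathrm{gr}^{k+1}$ is well defined. If $v$ is such a lift, then so is $\mathcal Tv$.

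We obtain commuting homogeneous operators $\bar{\mathcal T}$ and $\bar{\mathcal N}$ on the integral part of the associated graded. They are compatible with the pairing $\langle a(-z),b(z)\rangle$. At $z=0$ they reduce to multiplication by $-4H$ and $-D$. The matrix of $\bar{\mathcal T}$ does not involve $z$, and it defines $E^{\rm alg}$. The matrix of $\bar{\mathcal N}$ has a simple pole at $\varepsilon=0$, whose residue factors through $B$.

The recursion for the fundamental solution of $\mathcal T$ preserves the filtration. So its associated graded is the fundamental solution $\bar\Phi$ of $\bar{\mathcal T}$. The usual formula for the fundamental solution in terms of descendants gives $\langle\bar\Phi a,1\rangle=I_a$ at $z=1$, $t=w$.

It remains to remove $z$ from the matrix of $\bar{\mathcal N}$ near $\varepsilon=0$. We do this with an opposite filtration, as in [CIT].

*The residue at $t=0$.* Set $t=0$ and $z=1$, and call the residue $\Pi$. It respects sectors. In the untwisted sector it kills everything in the basis except $D$, which it sends to a nonzero multiple of $C$.

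Let $c$ generate $F$ in a twisted sector. Differentiating $Z*c=0$ and using (2) gives $Z*\partial_\varepsilon c=D*(\deg c)$. At the plus point, $Z$ is a unit and $D=-\sigma$. So the plus component of $B$ vanishes at $\varepsilon=0$, and $\Pi$ has rank at most one in this sector. The limit connection in the sector has rank two and preserves the skew form induced by $\langle a(-z),\iota b(z)\rangle$. Hence $\Pi$ is traceless there.

So $\Pi^2=0$. By (3), the degree one part of $\Pi$ has rank $r$. It follows that
$$\mathbb C\,\mathrm{pt}\subset\operatorname{span}(\mathrm{pt},H^2)+\operatorname{im}\Pi\subset\mathrm{pt}^\perp$$
is a self-dual flag opposite to the increasing filtration by degree. The residue $\Pi$ acts trivially on its graded pieces.

Extend the flag to flat subbundles near $\varepsilon=0$. Intersect them with the increasing filtration, and choose frames that are flat on the graded pieces. This is a holomorphic change of frame which preserves the pairing and fixes $1$ and $K$. In the new frame, the matrices of both operators at $t=0$ have pure degree one and do not involve $z$.

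*Nonzero $t$.* Factor $\bar\Phi=\Phi_+\Phi_-$ order by order in $t$. Here $\Phi_+-1$ has only nonnegative powers of $z$, and $\Phi_--1$ has only negative powers. By uniqueness of the factorisation, $\Phi_+$ is homogeneous and preserves the pairing. So it is polynomial in $t$ and $z$, and it fixes $1$. It is holomorphic in $\varepsilon$.

In the frame $\Phi_+$, the matrices of both operators are polynomial in $z$. They are also obtained from those at $t=0$ by the gauge transformation $\Phi_-$, so they have no positive powers of $z$. Hence they do not involve $z$. Their commutation gives the equation in (ii).

That equation shows that the residue $-\sum\alpha_i\otimes\alpha_i$ of $D*$ has pure degree one. The $\alpha_i$ kill $1$ and are independent on $V^1$. So at $\varepsilon=0$ they are pairings with vectors $C_i\in V^2$. This gives (i).

Since $I_{\rm pt}$ has no linear term, $E1$ has no degree zero component. The equation in (ii) gives the same for $D$. The remaining formulas follow from Lemma 4(b) and $4H\cup D=-\kappa C$. ∎

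## 5. The algebra near $\varepsilon=0$

Put $\mathsf C=\operatorname{span}(C_i)$, $M=\operatorname{span}(1,H,H^2,\mathrm{pt})$ and $W=\mathsf C^\perp=M\oplus\mathsf C$.

For $a\in W$, the operator $a*$ is holomorphic. At $\varepsilon=0$ it commutes with the residue of each $y_i*$, so each $C_i$ is an eigenvector of it. Define $\lambda_i$ and $v_i$ by the following equations at $\varepsilon=0$:
$$EC_i=\lambda_iC_i,\qquad C_i*C_j=\delta_{ij}v_iC_i .$$
The $\lambda_i$ are algebraic numbers, by Proposition 6(v). Let $E_M$ be the operator induced by $E(0)$ on $W/\mathsf C=M$.

**Lemma 7.** *The operator $E_M$ is multiplication by $4H$ on $\mathbb C[H]/(H^4-1)$.*

*Proof.* By self-adjointness, $E_M1=4H$ and
$$E_MH=4H^2+a_1H+a_2,\quad E_MH^2=4\,\mathrm{pt}+a_1H^2+a_3H+a_4,\quad E_M\mathrm{pt}=a_2H^2+a_4H+a_5 .$$
The coefficients of $\Phi(w)\mathrm{pt}=\sum S_kw^k$ satisfy $(k-\rho)S_k=\sum_{j\geq1} E_jS_{k-j}$. So the coefficients of $I_{\rm pt}(w,0)$ are sums of products of matrix entries along paths from $\mathrm{pt}$ to itself, with positive weights.

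By Lemma 2(b), $I_{\rm pt}(w,0)=1+w^4+O(w^8)$. The coefficients of $w^2,\dots,w^6$ give in turn $a_2=0$, $a_4=0$, $a_5=4$, $a_1=0$ and $a_3=0$. ∎

**Lemma 8.** *Each $v_i$ is nonzero, and*
$$\lambda_i^4-256=64(\kappa d_i^2-2)v_i^2. \tag{4}$$
*If $\lambda_i=\lambda_j$ with $i\ne j$, then $v_i/d_i=-v_j/d_j$ and $\lambda_i^4\ne256$. In particular, each value occurs at most twice among the $\lambda_i$.*

*Proof.* At $\varepsilon=0$, the Frobenius property and Proposition 6(iii) give
$$y_j*C_i\equiv\delta_{ij}(e_i+v_iy_i)\pmod{\mathsf C},\qquad (E-\lambda_i)y_i=f_i-\kappa d_iC .$$
Here $e_i\in M$ satisfies $\langle e_i,1\rangle=1$, and $f_i\in\operatorname{span}(1,H)$. Since $E$ commutes with $C_i*$,
$$(\lambda_i-E_M)e_i=v_if_i. \tag{5}$$
By Proposition 6(ii),
$$E'(0)C_i=(3-\deg)(D*C_i)\equiv n_i^{-1}(3-\deg)(e_i+v_iy_i)\pmod{\mathsf C}. \tag{6}$$

Let $\varepsilon\to0$ in the identity $\langle y_i*C_i,(E-\lambda_i)y_i\rangle=\langle y_i*y_i,(E-\lambda_i)C_i\rangle$. By (6), the right side tends to $-2v_i$. So
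$$\langle e_i,f_i\rangle=(\kappa d_i^2-2)v_i. \tag{7}$$
Pairing (5) with $1,H,H^2,\mathrm{pt}$ gives $\langle e_i,H\rangle=\lambda_i/4$ and $v_i\langle e_i,f_i\rangle=(\lambda_i^4-256)/64$. This proves (4).

Suppose that $v_i=0$. Then $C_i*C_i=O(\varepsilon)$. By (5), $e_i$ is an eigenvector of $E_M$, which is self-adjoint with simple spectrum. So $\langle e_i,e_i\rangle\ne0$. The limit of $\langle y_j*C_i,y_j*C_i\rangle=\langle y_j*y_j,C_i*C_i\rangle$ gives
$$\partial_\varepsilon\langle C_j,C_i*C_i\rangle|_{\varepsilon=0}=-\delta_{ij}\langle e_i,e_i\rangle/n_i .$$
Now differentiate $\langle y_i*C_i,(E-\lambda_i)C_i\rangle=\langle(E-\lambda_i)y_i,C_i*C_i\rangle$ at $\varepsilon=0$. The vector $f_i$ contributes nothing, by (6). We obtain
$$\tfrac32\langle e_i,e_i\rangle/n_i=\kappa d_i^2\langle e_i,e_i\rangle/n_i .$$
So $4\kappa d_i^2=6$, which contradicts Lemma 1.

Finally, let $\lambda_i=\lambda_j$ with $i\neq j$. At $\varepsilon=0$,
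$$\langle C_i*y_i,(E-\lambda_i)y_j\rangle=\langle C_i*y_j,(E-\lambda_i)y_i\rangle=0 .$$
Also $\langle e_i,f_j\rangle=\langle e_j,f_j\rangle$, because $f_j\in\operatorname{span}(1,H)$. By (7) we get $\kappa d_id_jv_i=(\kappa d_j^2-2)v_j$, and the same equation with $i,j$ exchanged. These give $v_i/d_i=-v_j/d_j$ and $\kappa(d_i^2+d_j^2)=2$. So $\kappa d_i^2\ne2$, and $\lambda_i^4\ne256$ by (4). ∎

**Lemma 9.** *For small $\varepsilon=s^2\ne0$, the operator $E$ has simple spectrum. Four eigenvalues are holomorphic in $\varepsilon$ and tend to the fourth roots of $256$. The others are holomorphic in $s$, of the form*
$$u_i^\pm=\lambda_i\pm2s\theta_i/n_i+O(s^2),\qquad\theta_i^2=-n_iv_i .$$
*The idempotent $p_i$ belonging to $u_i^+$ satisfies*
$$\langle p_i,p_i\rangle=\frac{s}{2v_i\theta_i}+O(s^2),\qquad\langle p_i,C\rangle=\frac{sd_i}{2\theta_i}+O(s^2).$$

*Proof.* Put $Y_i=sy_i$. The $\mathbb C\{s\}$-span of $W$ and the $Y_i$ is closed under multiplication. At $s=0$, each pair $C_i,Y_i$ spans an ideal, with unit $C_i/v_i$ and with $Y_i^2=-n_iC_i$. The quotient by these ideals is the semisimple algebra $M$. So the algebra at $s=0$ is semisimple, and its idempotents lift. In particular,
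$$p_i=\tfrac12(C_i/v_i+Y_i/\theta_i)+O(s)$$
in this lattice. This gives the two pairings.

By Proposition 6(ii), the $\varepsilon$-derivative of an eigenvalue of $E$ is the corresponding eigenvalue of $D*$. On $p_i$ this is $\theta_i/(n_is)+O(1)$, which gives $u_i^+$. Replacing $s$ by $-s$ gives $u_i^-$, and it fixes the other four idempotents. The eigenvalues are distinct by Lemma 8. ∎

## 6. Periods and reflections

Consider Dubrovin's second structure connection [Du]:
$$(\lambda-E)\partial_\lambda J=(1-\deg)J,\qquad\partial_\varepsilon J=-D*\partial_\lambda J. \tag{8}$$
By Proposition 6(ii), these equations are compatible, and the form $(J,J')=\langle(\lambda-E)J,J'\rangle$ is constant on solutions.

The vectors in $V^1$ are constant solutions. The radical of the form on $V^1$ is $R=V^1\cap\ker\rho$. So
$$\mathbb L=(V^1)^\perp/R$$
is a local system with a nondegenerate symmetric form. Its rank equals that of $\rho$, which is four if $\kappa\ne0$ and three if $\kappa=0$. The *period* of $J\in\mathbb L$ is the function $\pi_J=\langle(\lambda-E)J,1\rangle$.

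**Solutions at infinity.** Let $b(\varepsilon)$ be flat for the degree one part of $D*$. Take the termwise Laplace transform of $w^{\deg-2}\Phi(w)w^\rho\rho b$, using the rule
$$w^{n+\rho}\rho\longmapsto\rho\,\Gamma(n+1+\rho)\lambda^{-n-1-\rho}.$$
The factor $\rho$ cancels the poles of the Gamma function. The result solves (8), and it converges for large $\lambda$ because infinity is a regular singular point.

For this solution, $(\lambda-E)J$ is the transform of $(\deg-2)w^{\deg-3}\Phi w^\rho\rho b$. It has no component of degree two, so $J\in(V^1)^\perp$. If $\rho b=0$, then $J$ is the degree one part of $b$, which lies in $R$. Writing $\rho b=e^{\varepsilon D}\cup a$, we thus get an element of $\mathbb L$ for each $a\in\operatorname{im}\rho\subset K$. Its period is
$$\pi_a=\int_0^\infty e^{-\lambda w}\big\langle\Phi(w)\,w^{4H}e^{\varepsilon D}a,\,1\big\rangle\,dw\qquad\text{(termwise)}. \tag{9}$$

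Put $x=-4\log\lambda+4\Gamma'(1)$. For $a=\mathrm{pt},H^2,C,H$, the leading terms of $\lambda\pi_a$ are respectively
$$1,\qquad x,\qquad\varepsilon,\qquad\tfrac12\left(x^2-\tfrac14\kappa\varepsilon^2\right)+\text{const}. \tag{10}$$
The class $C$ is omitted when $\kappa=0$. These functions are independent. So our solutions form a basis of $\mathbb L$, and an element of $\mathbb L$ is determined by its period. Modulo $R$ the solutions are holomorphic at $\varepsilon=0$. Hence $\mathbb L$ extends across that line.

**Extension to an algebraic surface.** Put
$$\Sigma=\{(\lambda,\varepsilon)\in\mathbb C\times U:\det(\lambda-E^{\rm alg})\ne0\},$$
and shrink $U$ so that $\Sigma$ is a fibre bundle over $U\setminus\{0\}$.

By Proposition 6(v), the functions (9) are also periods of the first equation of (8) with $E^{\rm alg}$ in place of $E$. They therefore continue along every path in $\Sigma$. Their span is preserved by loops near $\lambda=\infty$, by (9). It is preserved by loops in a fibre over small $\varepsilon$, because there it is $\mathbb L$. These loops generate $\pi_1(\Sigma)$. So **$\mathbb L$ extends to a local system on the quasi-projective surface $\Sigma$.**

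The vector $1$ is isotropic and orthogonal to $V^1$ for the form $(\ ,\ )$. So the period map $(\lambda,\varepsilon)\mapsto[1]\in\mathbb P(\mathbb L)$ takes values in the quadric of isotropic lines. By (10), its image contains an open subset of the quadric. Hence the monodromy group of $\Sigma$ preserves the quadric.

**The line $\varepsilon=0$.** If $\kappa\ne0$, then
$$\nu=y_1-\kappa\sum_j\frac{d_jC_j}{\lambda-\lambda_j}$$
is a single-valued section of $\mathbb L$ on this line, and its period is zero there. It satisfies
$$(J,\nu)=-\kappa\langle J,C\rangle\quad(J\in\mathbb L),\qquad(\nu,\nu)=-\kappa. \tag{11}$$
Put $T=\nu^\perp$, or $T=\mathbb L$ if $\kappa=0$.

By Lemma 7 and (9), the periods of $T$ on this line are exactly the functions in (Mod). Identify $T$ with the traceless $2\times2$ matrices in such a way that $\begin{pmatrix}b/2&c\\-a&-b/2\end{pmatrix}$ has period a fixed multiple of $\varpi(a\tau^2+b\tau+c)$. The period vector is isotropic, so we can choose the multiple to make $(X,X)=-2\det X$. If $\kappa\ne0$, extend this to an isometry $\mathbb L\cong M_2(\mathbb C)$ by sending $\nu$ to a scalar matrix. The monodromy of the line is generated by the reflections in the $\gamma_k$.

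**Proposition 10.** *Let $\delta_i\in\mathbb L$, normalised by $(\delta_i,\delta_i)=-2$, be anti-invariant around $u_i^+$. The local monodromy there is the reflection in $\delta_i$. The function $\pi_{\delta_i}(\lambda,0)$ is holomorphic at $\lambda_i$ and has a simple zero there. Moreover,*
$$(\operatorname{tr}\delta_i)^2=2\kappa d_i^2 .$$

*Proof.* Drop the index $i$, except on $\lambda_i$. At a simple eigenvalue, the residue of (8) has rank one and trace $-\frac12$. So the monodromy is a reflection, and the invariant solutions are holomorphic. Near $u^+$ we have
$$\delta\sim\sqrt{-2/\langle p,p\rangle}\;(\lambda-u^+)^{-1/2}\,p .$$
This solution is orthogonal to the constant solutions. Since $\partial_\lambda\pi_J=-\langle J,1\rangle$, we get
$$\pi_\delta^2\sim-8\langle p,p\rangle(\lambda-u^+).$$

Put $\Delta=(\lambda-u^+)(\lambda-u^-)$. The equation $\Delta=0$ defines a smooth branch of the discriminant, simply tangent to the line $\varepsilon=0$ at $(\lambda_i,0)$. By Lemmas 8 and 9, at most one other branch passes through this point. If there is one, we claim that the two reflections commute.

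- If $\lambda_i^4=256$, the other branch is transverse, and the claim is clear.
- Otherwise the two branches have contact of order two. The local fundamental group is generated by two meridians $r_1,r_2$. The circle around $\lambda_i$ in the line $\varepsilon=0$ represents $(r_1r_2)^2$. It acts trivially on $T$ and on $\nu$, so again the reflections commute.

Thus the local monodromy preserves $\delta$ up to sign. So $\pi_\delta^2$ is single-valued, and by Hartogs' theorem it is holomorphic near $(\lambda_i,0)$. It is divisible by $\Delta$. By Lemma 9, along $\lambda=u^+$,
$$\frac{\pi_\delta^2}{\Delta}=\frac{-8\langle p,p\rangle}{u^+-u^-}\longrightarrow\frac1{v^2}.$$
Hence $\pi_\delta^2$ is a unit times $\Delta$, which gives the simple zero. It also shows that $\pi_\delta$ does not vanish on the other branch, so the other reflection fixes $\delta$.

If $\kappa=0$, the trace formula is trivial. Otherwise $\langle\delta,C\rangle$ is well defined modulo $R$. By what we have just shown, $\Xi=\langle\delta,C\rangle\sqrt\Delta$ is holomorphic near $(\lambda_i,0)$. Lemma 9 gives
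$$\Xi(u^+,s^2)^2=\frac{-2\langle p,C\rangle^2(u^+-u^-)}{\langle p,p\rangle}=d^2(u^+-\lambda_i)^2(1+O(s)).$$
So $\partial_\lambda\Xi(\lambda_i,0)=\pm d$. On the line $\varepsilon=0$, equation (8) shows that $\langle\delta,C\rangle$ is constant. It therefore equals $\pm d$.

By (11), the component of $\delta$ along $\nu$ has square $-\kappa d^2$. In terms of matrices, that square is $-\frac12(\operatorname{tr}\delta)^2$. ∎

## 7. Complex multiplication

**Proposition 11.** *For every $i$ we have $0\le\kappa d_i^2<2$. Either $\lambda_i=0$, or $\lambda_i^4=81$ and $\kappa d_i^2=\frac14$.*

*Proof.* If $\kappa\ne0$, the quadric is $\mathbb P^1\times\mathbb P^1$, with coordinates the image $\tau_1$ and the kernel $\tau_2$ of a matrix of rank one. The reflection in a matrix $\delta$ of determinant one acts by
$$(\tau_1,\tau_2)\longmapsto(\delta\tau_2,\delta^{-1}\tau_1). \tag{12}$$
Let $\Gamma\subset PGL_2(\mathbb C)$ be the group induced on $\tau_1$ by the monodromies that preserve the two rulings. If $\kappa=0$, let $\Gamma$ be the monodromy group of the conic. In both cases $\Gamma$ contains every $\delta_i\gamma_k^{-1}$. It also contains the group $\Gamma'$ generated by the $\gamma_k\gamma_l^{-1}$, which is commensurable with $PSL_2(\mathbb Z)$.

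*Step 1: $\Gamma$ is real and integral.* By residual finiteness, the representation lifts to $SL_2(\mathbb C)$ on a finite étale cover of $\Sigma$. Apply (CS).

In the orbicurve case, a component of the preimage of the line $\varepsilon=0$ has infinite monodromy. So it maps nonconstantly to the orbicurve, and the image of its fundamental group has finite index. Hence $\Gamma'$ has finite index in $\Gamma$.

In either case, therefore, $\Gamma$ has a normal subgroup $\Gamma''$ of finite index whose adjoint traces are integers of a real number field $\mathbb F$.

The group $\mathrm{Ad}(\Gamma'\cap\Gamma'')$ spans $\operatorname{End}(\mathfrak{sl}_2(\mathbb Q))$. Taking traces against it shows that $\mathrm{Ad}\,\Gamma''$ has entries in $\mathbb F$. Every element of $\mathrm{Ad}\,\Gamma$ normalises its $\mathbb F$-span, so it is a scalar multiple of a matrix over $\mathbb F$. Being special orthogonal of rank three, it is itself defined over $\mathbb F$. Thus $\Gamma\subset PGL_2(\mathbb F)$. Every element of $\Gamma$ has a power in $\Gamma''$, so the traces of its lifts to $SL_2(\mathbb C)$ are algebraic integers.

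*Step 2: $\lambda_i$ is a CM point.* Let $\delta=\delta_i$, with traceless part $\delta^\circ$. By Proposition 10, $\delta^\circ\ne0$, and $\delta$ fixes a point $\tau_0\in\mathbb H$ with $\lambda(\tau_0)=\lambda_i$. By Step 1, $\delta$ is projectively real. It is therefore an elliptic element of $SL_2(\mathbb R)$, and the trace formula gives $0\le\kappa d_i^2<2$.

The period of $\delta$ then has a simple zero at $\tau_0$ as a function of $\tau$. It also has a simple zero as a function of $\lambda$. So $\lambda$ is unramified at $\tau_0$, which means $\lambda_i^4\ne256$.

Both $\tau_0$ and $\lambda_i$ are algebraic. By (Sch), $\tau_0$ is quadratic. Hence $\delta^\circ$ is a real multiple of a rational matrix.

*Step 3: the discriminant.* We can now write
$$\operatorname{tr}(\delta^\circ\gamma_k)=\sqrt\mu\,\left(\tfrac12(\mathsf ak^2+\mathsf bk)+\mathsf c\right).$$
Here $\mathsf a,\mathsf b,\mathsf c$ are integers with $\mathsf a\equiv\mathsf b\pmod2$, and the values of the bracket for $k\in\mathbb Z$ have no common factor. By Step 1, the real number $\sqrt\mu$ is an algebraic integer. Solving for the matrix gives
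$$\delta^\circ=\frac{\sqrt\mu}{4\sqrt2}\begin{pmatrix}\mathsf b&4\mathsf c-\mathsf a\\-2\mathsf a&-\mathsf b\end{pmatrix},\qquad \mu\,(8\mathsf a\mathsf c-2\mathsf a^2-\mathsf b^2)=32\det\delta^\circ=32-16\kappa d_i^2. \tag{13}$$
So $\mu$ is a positive integer. By Lemma 1, the right side is $32$, $28$, $16$ or $12$.

If $\mathsf a$ were odd, the bracket in (13) would be congruent to $5$ modulo $8$. No such positive number divides any of these four. So write $\mathsf a=2a$, $\mathsf b=2b$ and $c=2\mathsf c-a$. Then $a\equiv c\pmod2$ and
$$2a\tau_0^2+2b\tau_0+c=0,\qquad\mu n\in\{8,7,4,3\},\quad\text{where } n=2ac-b^2 .$$

If $n\equiv3\pmod4$, then $a$ and $c$ are even, so $n\equiv7\pmod8$. Hence $n=7$, $\mu=1$ and $\kappa d_i^2=\frac14$. If $4\mid n$, then $a,b,c$ are all even.

After halving the equation in these two cases, $\tau_0$ is always a root of an integral quadratic with even leading coefficient and discriminant $-4$, $-8$ or $-7$. The point $2\tau_0$ then has the same discriminant. These discriminants have class number one, so $j(\tau_0)=j(2\tau_0)$, with value $1728$, $8000$ or $-3375$. By (1), $\lambda_i^4$ is $0$, $256$ or $81$ respectively. Step 2 excludes $256$. ∎

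**Corollary 12.** *The group $G$ is $\mathbb Z/2$, $\Gamma_\Delta$ or $\mathbb Z/4$. In the last two cases $\kappa=\frac14$.*

*Proof.* Suppose $\kappa\ne\frac14$. Since $4\kappa$ is an integer, Proposition 11 shows that all $\lambda_i$ vanish. By Lemma 8, $r\le2$, so $|G|\le2$. The trivial group is excluded by [Se].

Suppose $\kappa=\frac14$. Then all $d_i\le2$. At most two $\lambda_i$ vanish. The others have $d_i=1$ and $\lambda_i^4=81$. They are distinct, since a coincidence requires $\kappa(d_i^2+d_j^2)=2$ by the proof of Lemma 8. So $r\le6$.

By Lemma 1, the abelianisation of $G$ has an element of order four. Its order is at most $r$, so it is $\mathbb Z/4$. Thus $|G|=\sum d_i^2$ is $4$, $8$ or $12$. No group of order 8 has abelianisation $\mathbb Z/4$, and the only such group of order 12 is $\mathbb Z/3\rtimes\mathbb Z/4=\Gamma_\Delta$. ∎

## 8. Excluding $\mathbb Z/4$

Suppose that $G=\mathbb Z/4$. Then $\kappa=\frac14$, and $m$ is a power of 2. Put $\mathbb K=\mathbb C(e^{\varepsilon/m})$.

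The $I_a$ are series in $w^4$. So by (9), the rotation $\lambda\mapsto\sqrt{-1}\,\lambda$ preserves the span of the periods. Every eigenvalue of $E$ is a branch point of some period, so the rotation permutes the four numbers $\lambda_i$. They cannot all vanish. They are therefore the four fourth roots of $81$. In particular, **$\lambda=0$ is a regular point for all small $\varepsilon$.**

By (10), the functions $(\pi_{H^2}\pm\frac14\pi_C)/\pi_{\rm pt}$ are coordinates on the two rulings. Comparing them with $\tau$ on the line $\varepsilon=0$ gives
$$2\pi\sqrt{-1}\,\tau_{1,2}=-4\log\lambda\pm\varepsilon/4+O(\lambda^{-4}), \tag{14}$$
with opposite signs for $\tau_1$ and $\tau_2$. The error terms are series in $\lambda^{-4}$ with coefficients in $\mathbb K$.

Near each finite singular point, the periods are holomorphic on the double cover branched along the discriminant. So the period map extends continuously there. Together with (14), this shows that $\tau_1,\tau_2\in\mathbb H$ for all $\lambda\in\mathbb C$ when $\varepsilon$ is small. Define
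$$\Psi(\lambda,\varepsilon)=j(\tau_1)\,j(2\tau_2).$$

*$\Psi$ is a polynomial in $\lambda^4$.* On the quotient of the $\lambda$-line by the rotation, the monodromy is generated by three transformations:

- simultaneous translation of $\tau_1$ and $\tau_2$ by $1$;
- the reflection in $\gamma_0$;
- the reflection in one $\delta=\delta_i$.

The translation preserves $\Psi$. By (13) with $n=7$, the matrix $\sqrt2\,\delta$ is integral, with determinant 2, trace $\pm1$ and even lower left entry. Exactly one of its diagonal entries is even. Changing the sign of the scalar matrix assigned to $\nu$, if necessary, makes its first column even. The matrix $\sqrt2\,\gamma_0$ also has even first column.

Such a matrix lies in $SL_2(\mathbb Z)\operatorname{diag}(2,1)$. By (12), the corresponding reflection exchanges $j(\tau_1)$ and $j(2\tau_2)$. So $\Psi$ is an entire function of $\lambda^4$. By (14), it is a cubic polynomial in $\lambda^4$ with coefficients in $\mathbb K$ and leading coefficient $e^{\pm\varepsilon/4}$.

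*$\Psi$ is a cube.* By (1), $\Psi(\lambda,0)=(\lambda^4+144)^3$. So for small $\varepsilon$ the zeros of $\Psi$ lie near $\lambda^4=-144$, where $\tau_1$ and $\tau_2$ are holomorphic. All zeros of $j$ are triple. Hence $\Psi$ is the cube of a linear polynomial in $\lambda^4$.

*Its constant term does not depend on $\varepsilon$.* Near the regular point $\lambda=0$, the rotation acts on the period map by a fixed transformation. This is a product of translations and reflections in the $\gamma_k$. So it acts by a single element $\gamma\in\Gamma_0(2)^+$ on both coordinates, possibly exchanging them.

Restricting to $\varepsilon=0$ shows that $\gamma$ is elliptic of order four. The square $(\gamma^2,\gamma^2)$ of the transformation has exactly one fixed point in $\mathbb H\times\mathbb H$. The period point at $\lambda=0$ is this fixed point for all small $\varepsilon$. Hence $\Psi(0,\varepsilon)=144^3$.

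We conclude that
$$\Psi=\left(e^{\pm\varepsilon/12}\lambda^4+144\right)^3 .$$
The coefficient of $\lambda^4$ shows that $e^{\varepsilon/12}\in\mathbb K$. This is impossible, because $3\nmid m$. So $G\ne\mathbb Z/4$, and Theorem A follows from Corollary 12. ∎
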